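\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{remarks*}{Remarks}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\oG}{\overline{\Gamma}}

\begin{document}

\title{On the degrees of algebra generators of the tautological rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for $g\ge 1$ the ring $R^*(\Mbar_{g,n})$ is generated in degrees
at most $5g-2$, however large $n$ is, and that generators of degree $3g$ are
needed for large $n$. In genus one and two the optimal bounds are $3$ and $6$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Tautological rings}
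We work over $\mathbb{C}$, and take Chow groups and cohomology with rational
coefficients. A stable graph $\Gamma$ of genus $g$ with $n$ legs determines a
gluing morphism
\[
 \xi_\Gamma:\prod_v \Mbar_{g(v),n(v)}\longrightarrow \Mbar_{g,n}.
\]
If $\alpha=\prod_v\alpha_v$ is a product of tautological classes on the
factors, we put $[\Gamma,\alpha]=\xi_{\Gamma*}\alpha$ and
$[\Gamma]=[\Gamma,1]$. The degree of $[\Gamma,\alpha]$, that is, its
codimension, is $|E(\Gamma)|+\deg\alpha$. The tautological ring
$R^*(\Mbar_{g,n})\subset A^*(\Mbar_{g,n})$ is spanned by the classes
$[\Gamma,\alpha]$ in which each $\alpha_v$ is a monomial in $\kappa$ and $\psi$
classes \cite[Appendix A]{GP}.

This describes the ring as a vector space. Our concern is with generating it as
an algebra.

\begin{definition}
A tautological class is \emph{decomposable} if it is a sum of products of two
tautological classes of positive degree. Let $N(g)\le\infty$ be the least $N$
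such that $R^*(\Mbar_{g,n})$ is generated in degrees at most $N$ for all $n$.
\end{definition}

\subsection{Main result}
We show that $N(g)$ is finite and grows linearly with $g$.

\begin{theorem}\label{t:upper}
Let $g\ge1$. For every $n$, the $\QQ$-algebra $R^*(\Mbar_{g,n})$ is generated
by classes $[\Gamma,\alpha]$ of degree at most $5g-2$ whose graphs have at most
$4g-1$ vertices. For $g=2$ these two bounds can be lowered to $6$ and $5$.
\end{theorem}

\begin{theorem}\label{t:lower}
Let $g\ge1$ and $n\ge n_0:=2g^2+9g+1$. There are $(2g+1)^{n-n_0}$ boundary
strata of codimension $3g$ whose classes in $H^{6g}(\Mbar_{g,n})$ are linearly
independent modulo sums of products of cohomology classes of positive degree.
\end{theorem}

Theorem~\ref{t:lower} allows arbitrary cohomology classes as factors. It
therefore bounds from below the generators of the cohomology ring and of the
Chow ring, as well as those of the tautological ring.

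\begin{corollary}\label{c:main}
We have $N(1)=3$, $N(2)=6$, and $3g\le N(g)\le 5g-2$ for all $g\ge1$. For fixed
$g$ and large $n$, the minimal number of generators of $R^*(\Mbar_{g,n})$ lies
between positive constant multiples of $(2g+1)^n$ and $n^{g-1}(4g-1)^n$. It has
exact order $3^n$ for $g=1$ and $5^n$ for $g=2$.
\end{corollary}

We do not determine the exact value of $N(g)$ for $g\ge3$.

\subsection{Motivation: Keel's theorem}
In genus zero the problem has a classical answer.

\begin{theorem}[\cite{Ke} Keel]
The ring $A^*(\Mbar_{0,n})$ is generated by the boundary divisors.
\end{theorem}

So $N(0)=1$. There is also an answer for smooth curves without markings, which
was conjectured by Faber.

\begin{theorem}[\cite{Mo} Morita, in cohomology; \cite{Io2} Ionel]
The ring $R^*(\mathcal{M}_g)$ is generated by
$\kappa_1,\dots,\kappa_{[g/3]}$.
\end{theorem}

For stable curves of positive genus, divisors are not enough. Belorousski
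\cite{Be} found this already on $\Mbar_{1,6}$. Molcho, Pandharipande and
Schmitt \cite{MPS} proved that $\lambda_g$ is not a polynomial in divisor
classes on $\Mbar_g$ for $g\ge3$, and studied the subalgebras generated in low
degree. Tosteson \cite{To} described how a homology group of fixed degree
varies with $n$, but this does not limit the degrees in which generators occur.
The hard Lefschetz theorem does limit them for the cohomology ring, to half of
the dimension, a bound which grows with $n$.

It is thus natural to ask whether Keel's theorem survives in positive genus in
the form $N(g)<\infty$. To our knowledge no bound independent of $n$ was
available. Theorem~\ref{t:upper} gives one, and Theorem~\ref{t:lower} shows
that it is within a factor $5/3$ of the truth.

\subsection{Products of strata}
Two known results are used. The first is the boundary form of the vanishing
theorems of Ionel \cite{Io1} and Graber--Vakil \cite{GV}.

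\begin{theorem}[\cite{FP} Proposition 2]\label{t:FP}
A monomial in $\kappa$ and $\psi$ classes on $\Mbar_{g,n}$ of degree at least
$\max(g,1)$ is a linear combination of classes $[\Gamma,\alpha]$ in which
$\Gamma$ has an edge.
\end{theorem}

Call $[\Gamma,\alpha]$ \emph{reduced} if $\alpha_v=1$ at each rational vertex,
and $\alpha_v$ is a monomial in $\kappa$ and $\psi$ of degree less than $g(v)$
at each other vertex. Applying Theorem~\ref{t:FP} repeatedly at the vertices,
we see that reduced classes span $R^*(\Mbar_{g,n})$. By induction on the
degree, the reduced classes which are not decomposable generate it.

The second result is the rule for multiplying strata. A \emph{generic
$(\Xi,\Gamma')$-graph} is a stable graph $\Gamma''$, together with edge
contractions $\Gamma''\to\Xi$ and $\Gamma''\to\Gamma'$, such that every edge of
$\Gamma''$ survives in $\Xi$ or in $\Gamma'$.

\begin{theorem}[\cite{GP} Appendix A]\label{t:GP}
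We have
\[
 [\Xi]\cdot[\Gamma',\alpha']
 =\sum_{\Gamma''}\Bigl[\Gamma'',\ \alpha'|_{\Gamma''}
   \prod_{e}(-\psi_e'-\psi_e'')\Bigr].
\]
The sum is over isomorphism classes of generic $(\Xi,\Gamma')$-graphs. The
product is over the edges $e$ which survive in both $\Xi$ and $\Gamma'$, and
$\psi_e',\psi_e''$ are the cotangent classes at the two ends of $e$.
\end{theorem}

The \emph{valence} $k(v)$ of a vertex is the number of half-edges at $v$ other
than legs. A vertex is \emph{marked} if it carries a leg. A rational vertex is
a \emph{tail} if $k(v)=1$, and a \emph{bead} if $k(v)=2$. By stability, tails
and beads are marked.

A reduced class of large degree has a tail or many beads. For
Theorem~\ref{t:upper} we use the beads to find a product in which the sum above
collapses to a multiple of the given class. For Theorem~\ref{t:lower} we
construct alternating sums of products of $\Mbar_{0,4}$ on which all products
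of classes integrate to zero.

\begin{remarks*}
(i) In genus one the generators will be the boundary divisors and the strata
whose graphs are cycles of two or three rational vertices. By Petersen's
theorem \cite{Pe} that the even cohomology of $\Mbar_{1,n}$ is spanned by
strata, they also generate $H^{2*}(\Mbar_{1,n})$.

(ii) The edge colourings in Proposition~\ref{p:graph} are those used by
Grasegger, Legersk\'y and Schicho \cite{GLS} to construct flexible realizations
of graphs. The graphs $G_g$ there are among the extremal graphs without a
matching cut studied by Bonsma, Farley and Proskurowski \cite{BFP}. We prove
what we need about them.
\end{remarks*}

\section{The Proof}

Theorem~\ref{t:upper} is proved in the first three subsections and
Theorem~\ref{t:lower} in the last. We begin with four criteria for
decomposability.

\begin{proposition}\label{p:dec}
Let $g\ge1$, and let $[\Gamma,\alpha]$ be reduced of degree at least $2$. It is
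decomposable in each of the following situations.
\begin{enumerate}
\item[(a)] $\Gamma$ has a tail.
\item[(b)] $\Gamma$ contains a path $u,a,b,v$ through four distinct vertices,
where $a$ and $b$ are beads, and either no edge joins $u$ to $v$, or $u$ and
$v$ are both rational.
\item[(c)] $g\ge2$, and $\Gamma$ contains a triangle $u,a,b$, where $a$ and $b$
are beads and $u$ is rational of valence $3$.
\item[(d)] $V(\Gamma)=S\sqcup\{a_1,\dots,a_k\}\sqcup T$ with $k\ge1$, and the
following hold. The sets $S$ and $T$ span connected subgraphs, no edge joins
them, and $S$ contains a marked vertex. Each $a_i$ is a bead adjacent to a
vertex of $S$ and to a vertex $t_i\in T$. There are $k$ vertex-disjoint paths
in $T$, possibly of length zero, joining $t_1,\dots,t_k$ to marked vertices.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Let $I$ be the set of legs of the tail, choose $i\in I$, and let $\pi$ be
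the morphism forgetting $I\setminus\{i\}$. On the boundary divisor
\[
 D_I\cong\Mbar_{0,|I|+1}\times\Mbar_{g,n-|I|+1}
\]
the morphism $\pi$ is the second projection. Let $\Gamma_0$ be obtained from
$\Gamma$ by replacing the tail and its edge by the leg $i$. The projection
formula gives $[\Gamma,\alpha]=[D_I]\cdot\pi^*[\Gamma_0,\alpha]$.

\smallskip
The other three parts follow one pattern. We choose a nonempty proper subset
$M$ of the edges. Let $\Xi$ be obtained from $\Gamma$ by contracting the edges
outside $M$, and $\Gamma'$ by contracting those in $M$. We extend $\alpha$ to a
tautological class $\alpha'$ on the space of $\Gamma'$, and show that
$[\Xi]\cdot[\Gamma',\alpha']$ is a positive multiple of $[\Gamma,\alpha]$. The
graph $\Gamma$ itself is a generic $(\Xi,\Gamma')$-graph, so it is enough to
show that every term in Theorem~\ref{t:GP} equals $[\Gamma,\alpha]$. In a
generic graph $\Gamma''$, call an edge \emph{new} if it is contracted in
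$\Gamma'$. Every new edge survives in $\Xi$.

In (b) and (d) the extension is obtained as follows. Suppose that an edge from
a bead $a$ to a vertex $u$ is contracted, producing a vertex $w$. Forgetting
the legs of $a$ maps the moduli space of $w$ to that of $u$, with the other
half-edge of $a$ taking the place of the contracted edge. On the divisor where
$w$ splits into $u$ and $a$, this map is the projection. We let $\alpha'_w$ be
the pullback of $\alpha_u$.

\smallskip
(b) Take $M=\{ua,bv\}$. Let $A$ and $B$ be the sets of legs of $a$ and $b$, and
let $w\ne w'$ be the vertices of $\Gamma'$ formed from $u,a$ and from $b,v$.
The graph $\Xi$ has a bead with legs $A\cup B$. Its preimage $\Sigma$ in a
generic graph $\Gamma''$ is a tree of rational vertices, with legs exactly
$A\cup B$. Exactly two edges leave $\Sigma$, namely the two edges of $\Xi$.

Let $z\in\Sigma$ have valence at most $2$. We claim that $z$ meets a new edge.
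It is marked, so it lies over $w$ or $w'$, say over $w$. If it met no new edge,
it would be the whole preimage of $w$. Then $u$ would be rational and unmarked,
with $k(u)=k(w)\le2$, contradicting stability.

It follows that no vertex of $\Sigma$ has valence $1$. Indeed, its only edge
would leave $\Sigma$, so $\Sigma$ would be a single vertex with only one
outgoing edge. Since $\sum_{z\in\Sigma}(k(z)-2)=0$, all vertices of $\Sigma$
have valence $2$, and each of them meets a new edge.

There are at most two new edges, and each has just one end in $\Sigma$. Also
$\Sigma$ has a vertex over $w$ and a vertex over $w'$. Hence $\Sigma$ consists
of two beads, with legs $A$ and $B$, and both edges of $\Xi$ are new. In
particular there is no excess factor. The two beads are joined by an edge $f$
of $\Gamma'$ from $w$ to $w'$, and $f$ determines $\Gamma''$.

If no edge of $\Gamma$ joins $u$ to $v$, then $f$ is the edge $ab$, and the
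term is $[\Gamma,\alpha]$. If $u$ and $v$ are rational, then
$\alpha_u=\alpha_v=1$. Exchanging the parallel edges $f$ and $ab$ preserves
$(\Gamma',\alpha')$, so the term is again $[\Gamma,\alpha]$.

\smallskip
(c) Take for $M$ the three edges of the triangle. In $\Gamma'$ they become a
vertex $w$ of genus $1$ and valence $1$, and we put $\alpha'_w=1$. The graph
$\Xi$ is a triangle with vertices $a,b,z$, where $g(z)=g-1>0$. In a generic
graph $\Gamma''$, the edge at $w$ separates the preimage $W$ of $w$ from the
remaining part $W'$, which has genus $g-1$.

The triangle $\Xi$ lifts to a simple cycle of $\Gamma''$. This cycle cannot use
a separating edge, so it lies in $W$ or in $W'$. If it lay in $W'$, then $W$
would map to one vertex of $\Xi$. This is impossible, because $W$ carries the
legs of both $a$ and $b$. So the three edges of $\Xi$ lie in $W$ and are new.

They are the only edges of $W$, so $W$ is a triangle of rational vertices. As
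$W'$ has positive genus, it is attached to the vertex over $z$. Thus
$\Gamma''=\Gamma$, with no excess factor.

\smallskip
(d) First contract the $k$ paths and push $\alpha$ forward. This does not
change the class. We may therefore assume that the $t_i$ are distinct and
marked. The classes $\alpha_{t_i}$ are now arbitrary tautological classes,
which does not affect the construction of $\alpha'$.

Take $M=\{a_1t_1,\dots,a_kt_k\}$, and let $w_i$ be the vertex of $\Gamma'$
formed from $a_i$ and $t_i$. The graph $\Xi$ has $k$ edges joining two
vertices. One vertex, $s$, comes from $S\cup\{a_1,\dots,a_k\}$, and the other,
$t$, comes from $T$.

Let $\Gamma''$ be a generic graph. Each $w_i$ carries legs belonging to $s$ and
legs belonging to $t$, so its preimage contains a new edge. There are at most
$k$ new edges. Hence each $w_i$ is split by exactly one new edge, into a vertex
$a_i''$ over $s$ and a vertex over $t$, and no other vertex is altered. There
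is no excess factor, and each edge of $\Gamma'$ lies entirely over $s$ or
entirely over $t$.

Since $S$ is connected and marked, it lies over $s$. So do the $k$ edges from
$S$ to the $w_i$, which must therefore end at the $a_i''$. The subgraph formed
by $S$, these edges and the $a_i''$ already accounts for all the legs and all
the genus of $s$. Thus each $a_i''$ is rational and has the legs of $a_i$.
Anything else over $s$ would consist of trees of unmarked rational vertices,
each attached by a single edge, and stability excludes these. Therefore
$\Gamma''=\Gamma$.
\end{proof}

In the next three subsections $[\Gamma,\alpha]$ is a reduced class which is not
decomposable. If its degree is $1$, then $\Gamma$ has at most two vertices and
there is nothing to prove. So we assume that its degree is at least $2$. By
Proposition~\ref{p:dec}(a), $\Gamma$ has no tail.

\subsection{Case $g=1$}
Here $\alpha=1$, so $\Gamma$ has at least two edges. If $\Gamma$ had a vertex
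of genus $1$, it would be a tree and would have a tail. So all its vertices are
rational and, as there is no tail, $\Gamma$ is a cycle of beads. By
Proposition~\ref{p:dec}(b), the cycle has length at most $3$. This proves
Theorem~\ref{t:upper} for $g=1$.

\subsection{Case $g=2$}
The count in this subsection is valid for all $g\ge2$, and will be used again.
Put
\[
 \Phi=|E(\Gamma)|+\sum_v g(v).
\]
The degree of $[\Gamma,\alpha]$ is at most $\Phi$, and
$|V(\Gamma)|=\Phi+1-g$. It therefore suffices to show that $\Phi\le6$ for
$g=2$, and that $\Phi\le5g-2$ for $g\ge3$.

Remove the legs of $\Gamma$ and suppress its beads. The result is a stable
graph $\oG$ of genus $g$ without legs. Each edge $e$ of $\oG$ corresponds to a
path of $\Gamma$ with some number $b_e\ge0$ of beads in its interior. We call
this path a \emph{chain} if $b_e\ge1$. The numbers $b_e$ are restricted as
follows.
\begin{itemize}
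\item If $e$ is not a loop, then $b_e\le2$. Otherwise
Proposition~\ref{p:dec}(b) applies to an end of $e$ and the next three beads.
If both ends are rational, (b) also excludes $b_e=2$.
\item If $e$ is a loop at $v$, the same argument gives $b_e\le3$, and
$b_e\le2$ if $v$ is rational.
\item If $e$ is a loop at a rational vertex of valence $3$, then $b_e\le1$, by
Proposition~\ref{p:dec}(c).
\end{itemize}

For each edge with $b_e\ge2$, assign the surplus $b_e-1$ to one of its ends,
choosing an end of positive genus if $e$ is not a loop. Let $x_v$ be the total
assigned to $v$. The restrictions above give
\begin{equation}\label{e:x}
 \begin{cases}
 x_v\le k(v) & \text{if } g(v)>0,\\
 x_v\le \#\{\text{loops at } v\}\le k(v)/2 & \text{if } g(v)=0,\\
 x_v=0 & \text{if } g(v)=0 \text{ and } k(v)=3.
 \end{cases}
\end{equation}
If $c$ is the number of chains, then
\begin{equation}\label{e:Phi}
 \Phi=|E(\oG)|+c+\sum_{v\in V(\oG)}\bigl(g(v)+x_v\bigr).
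\end{equation}

Now $c\le|E(\oG)|=\frac12\sum k(v)$, and each vertex of $\oG$ satisfies
\[
 g(v)+k(v)+x_v\le 3\bigl(2g(v)-2+k(v)\bigr).
\]
For rational $v$ this says $x_v\le2k(v)-6$, which follows from \eqref{e:x}. For
$g(v)>0$ it follows from \eqref{e:x} and $5g(v)+k(v)\ge6$. Summing over the
vertices gives $\Phi\le6g-6$. This proves Theorem~\ref{t:upper} for $g=2$.

\subsection{Case $g\ge3$}
A \emph{hub} is a connected component of the graph obtained from $\Gamma$ by
deleting the beads. The genus of a hub is its first Betti number plus the sum
of the genera of its vertices. Let $H$ be the connected graph whose vertices
are the hubs and whose edges are the $c$ chains. If there are $r$ hubs, of
total genus $\gamma$, then
\begin{equation}\label{e:genus}
 g=\gamma+c-r+1,\qquad \gamma\ge\sum_v g(v).
\end{equation}

\begin{proposition}\label{p:chains}
We have $c+\gamma\le 2g+1$.
\end{proposition}

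\begin{proof}
If $r=1$, this follows from \eqref{e:genus}. Suppose that $r\ge2$. For a set
$X$ of hubs, let $c(X)$ be the number of chains with both ends in $X$, and let
$\gamma(X)$ be the total genus of the hubs in $X$. Call $X$ \emph{dense} if it
is connected in $H$, has at least two elements, and satisfies
\[
 c(X)+\gamma(X)\ge 2|X|-3.
\]
Two adjacent hubs form a dense set. Choose a maximal dense set $X$. If it
contains every hub, then
\[
 c+\gamma\ge 2r-3=2(c+\gamma)-2g-1
\]
by \eqref{e:genus}, which is the assertion.

Suppose not, and let $Y$ be a connected component of $H\setminus X$. Each hub
of $Y$ is joined to $X$ by at most one chain, since otherwise it could be added
to $X$. Let $T$ consist of the vertices of the hubs in $Y$ and the beads of the
chains with both ends in $Y$. On each chain from $X$ to $Y$, let $a_i$ be the
bead nearest to $Y$, and let $t_i\in T$ be its neighbour. The $t_i$ lie in
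distinct hubs. Let $S$ be the set of all the remaining vertices of $\Gamma$.

The sets $S$ and $T$ span connected subgraphs, and no edge joins them. The set
$S$ contains a marked vertex, namely a bead on a chain inside $X$. So
Proposition~\ref{p:dec}(d) gives a contradiction as soon as we find the
disjoint paths. There are three possibilities.
\begin{enumerate}
\item[(i)] $Y$ contains a cycle, possibly a loop. Then we can assign to the
hubs of $Y$ distinct chains of $Y$, each chain incident to its hub. Join $t_i$,
through its hub, to the first bead of the assigned chain.
\item[(ii)] $Y$ is a tree, and some hub $h$ of $Y$ contains a marked vertex or
is not joined to $X$. Assign to every other hub the chain leading from it
towards $h$, and proceed as in (i). If $h$ contains some $t_i$, join $t_i$ to a
marked vertex inside $h$.
\item[(iii)] $Y$ is a tree, its hubs have no marked vertices, and each is
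joined to $X$ by one chain. Some hub has degree at most $1$ in the tree $Y$. At
most two edges of $\Gamma$ leave that hub, so it has positive genus by
stability. Adding $Y$ to $X$ then increases $c(X)+\gamma(X)$ by at least
$(|Y|-1)+|Y|+1=2|Y|$. So $X\cup Y$ is dense, contrary to the choice of $X$.
\end{enumerate}
Each possibility leads to a contradiction.
\end{proof}

The dimension formula for the stratum of $\oG$ reads
\[
 3g-3=|E(\oG)|+\sum_{v\in V(\oG)}\bigl(3g(v)-3+k(v)\bigr).
\]
Substituting in \eqref{e:Phi}, we get
\[
 \Phi=3g-3+c-\sum_{v\in V(\oG)}\epsilon_v,\qquad
 \epsilon_v=2g(v)-3+k(v)-x_v .
\]
If $g(v)>0$, then \eqref{e:x} gives $\epsilon_v\ge2g(v)-3\ge-g(v)$. If
$g(v)=0$, it gives $\epsilon_v\ge0$, unless $v$ has valence $4$ and two loops.
That exception occurs only for $g=2$. By \eqref{e:genus} and
Proposition~\ref{p:chains},
\[
 \Phi\le 3g-3+c+\gamma\le 5g-2 .
\]
This finishes the proof of Theorem~\ref{t:upper}.

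\subsection{The lower bound}
Let $G_g$ be the graph with vertices $o$, $x_0,\dots,x_{g-1}$, $y_1,\dots,y_g$
and edges
\[
 ox_0,\qquad oy_j\ \ (1\le j\le g),\qquad
 x_{j-1}x_j,\ x_jy_j\ \ (1\le j\le g-1),\qquad x_{g-1}y_g .
\]
It has $2g+1$ vertices and $3g$ edges, so its first Betti number is $g$. For
example, $G_1$ is a triangle and $G_2$ is the complete bipartite graph
$K_{2,3}$.

\begin{proposition}\label{p:graph}
Colour the edges of $G_g$ red and blue, using both colours. Then there are two
distinct vertices joined both by a red path and by a blue path.
\end{proposition}

\begin{proof}
Suppose not. Call the components of the red spanning subgraph \emph{rows}, and
those of the blue one \emph{columns}. A row and a column have at most one
common vertex, and adjacent vertices share a row or a column. Let $K$ be the
union of the row and the column of $o$. It contains $x_0$ and all the $y_j$.

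For $z\notin K$, call a vertex of $K$ a \emph{foot} of $z$ if it shares a row
or a column with $z$. There is at most one foot in the row of $z$ and at most
one in its column. Every neighbour of $z$ in $K$ is a foot.

Assume that some $x_j$ is not in $K$, and take $j$ minimal. Then $j\ge1$, and
the two feet of $x_j$ are $x_{j-1}$ and $y_j$. We claim that for
$j\le i\le g-1$ the vertex $x_i$ is not in $K$ and has two feet, both among
$x_{j-1},y_j,\dots,y_i$. Suppose this holds for some $i<g-1$. The neighbour
$x_{i+1}$ is not a foot of $x_i$, so it is not in $K$. It shares a row or a
column with $x_i$, so one of its feet is a foot of $x_i$. The other is
$y_{i+1}$, and the claim follows. But now $y_g$ is a third foot of $x_{g-1}$,
which is impossible.

So all vertices lie in $K$. No edge joins a vertex other than $o$ in the row of
$o$ to a vertex other than $o$ in its column. Since $G_g\setminus\{o\}$ is
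connected, all vertices lie in one row, or all lie in one column. Then only one
colour is used, a contradiction.
\end{proof}

Write $V$ and $E$ for the sets of vertices and edges of $G_g$. Order $V$ and
orient the edges. Label the $n$ markings as follows:
\begin{itemize}
\item one marking $p_v$ for each $v\in V$;
\item two markings $s_e,t_e$ for each $e\in E$;
\item one marking $q_{vw}$ for each pair $v<w$ in $V$;
\item a set $F$ of $n-n_0$ further markings.
\end{itemize}
This is consistent, since $(2g+1)+6g+\binom{2g+1}{2}=n_0$.

Fix a map $\chi:F\to V$ and a set $J$ of pairs $v<w$. For each vertex $v$, take
a fixed smooth rational curve $C_v$ carrying $p_v$ and the markings in
$\chi^{-1}(v)$. Place $q_{vw}$ on $C_w$ if $(v,w)\in J$, and on $C_v$
otherwise. For each edge $e$, take a varying curve $P_e\in\Mbar_{0,4}$. Two of
its points are the markings $s_e,t_e$. Glue the other two to fixed points of
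the curves $C_v$ at the two ends of $e$. This defines a morphism
\[
 f_{\chi,J}:(\PP^1)^E=(\Mbar_{0,4})^E\longrightarrow\Mbar_{g,n}.
\]
For $R\subset E$, let $Z^R_{\chi,J}$ be the pushforward in homology of the
class of $(\PP^1)^R\times\{\mathrm{pt}\}$. Put
\[
 Z_\chi=\sum_J(-1)^{|J|}Z^E_{\chi,J}\ \in H_{6g}(\Mbar_{g,n}).
\]

\emph{The cycles $Z_\chi$ annihilate products.} Let $\alpha$ and $\beta$ be
cohomology classes of positive degrees adding up to $6g$. If the degrees are
odd, both classes pull back to zero on $(\PP^1)^E$. Otherwise the K\"unneth
formula gives
\begin{equation}\label{e:kunneth}
 \int_{Z_\chi}\alpha\beta=\sum_{E=R\sqcup B}\ \sum_J(-1)^{|J|}
 \int_{Z^R_{\chi,J}}\alpha\ \int_{Z^B_{\chi,J}}\beta ,
\end{equation}
where $2|R|=\deg\alpha$. Both $R$ and $B$ are nonempty. Fix them, and regard
them as the red and the blue edges. Let $v<w$ be the vertices given by
Proposition~\ref{p:graph}.

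In the family defining $Z^R_{\chi,J}$, the curves $P_e$ with $e\in B$ are
constant. The components along a blue path from $v$ to $w$ therefore form a
constant connected subcurve $D$, which contains $C_v$ and $C_w$. The curves
remain stable when $q_{vw}$ is erased. Viewing $\Mbar_{g,n}$ as the universal
curve over $\Mbar_{g,n-1}$ and letting $q_{vw}$ move along $D$, we obtain a
morphism
\[
 (\PP^1)^R\times D\longrightarrow\Mbar_{g,n}.
\]
Since $D$ is connected, $Z^R_{\chi,J}$ is unchanged when $(v,w)$ is added to or
removed from $J$. A red path from $v$ to $w$ shows the same for
$Z^B_{\chi,J}$. The terms of the inner sum in \eqref{e:kunneth} thus cancel in
pairs, and $\int_{Z_\chi}\alpha\beta=0$.

\emph{The cycles $Z_\chi$ detect strata.} For $\chi':F\to V$, let
$\Gamma_{\chi'}$ be $G_g$ with all vertices rational and with the following
legs. The vertex $v$ carries $p_v$, the $q_{vw}$ with $w>v$, the markings in
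$\chi'^{-1}(v)$, the $s_e$ for edges starting at $v$, and the $t_e$ for edges
ending at $v$. This is a stable graph of genus $g$ with $3g$ edges.

Suppose that the dual graph of a fibre of $f_{\chi,J}$ contracts to
$\Gamma_{\chi'}$. The markings on the irreducible curve $C_v$ all end up at the
same vertex as $p_v$. This forces $J=\emptyset$ and $\chi=\chi'$.

Moreover, $s_e$ and $t_e$ end up at different vertices. So each $P_e$ is
reducible, and its node separates $s_e$ from $t_e$ and is not contracted. These
nodes account for all $3g$ edges of $\Gamma_{\chi}$, so every other node is
contracted. Hence $s_e$ lies on the component of $P_e$ attached to the curve at
the starting vertex of $e$.

This singles out one point of $(\PP^1)^E$, and the fibre there does contract to
$\Gamma_\chi$. The intersection is transverse, because the smoothing parameters
of the $3g$ nodes are local coordinates on $(\PP^1)^E$. Therefore
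\[
 \int_{Z_\chi}[\Gamma_{\chi'}]=0\quad\text{for }\chi\ne\chi',
 \qquad \int_{Z_\chi}[\Gamma_\chi]>0 .
\]
As the $Z_\chi$ annihilate products, the $(2g+1)^{n-n_0}$ classes
$[\Gamma_\chi]$ are linearly independent modulo products. This proves
Theorem~\ref{t:lower}.

It remains to count generators for Corollary~\ref{c:main}. The lower bound is
Theorem~\ref{t:lower}. For the upper bound, the generators found above are
reduced classes. Once the legs are removed, their graphs belong to a finite
list depending only on $g$. On a graph with $m$ vertices there are at most
$m^n$ ways to place the legs. There are then $O(n^{g-1})$ reduced decorations,
because $\deg\alpha\le g-1$. This gives $O(n^{g-1}(4g-1)^n)$ generators. For
$g=2$ we have $m\le5$, and a nontrivial decoration requires a vertex of genus
$2$. Such a generator has no tail, so its graph is a single vertex. The number
of generators is therefore $O(5^n)$, and Corollary~\ref{c:main} follows.

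\end{document}
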